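# Quantile Shares with Indivisible Goods and Arbitrary Entitlements

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $q$-quantile share [Babichenko, Feldman, Holzman and Narayan '24] judges a bundle against a lottery. An agent with entitlement $b$ imagines receiving each good independently with probability $b$, and asks for the $q$-quantile of the outcome. The notion applies to all monotone preferences. However, the published guarantees for constant $q$ at this generality assume both equal entitlements and the rainbow Erdős Matching Conjecture.

In this paper we remove both assumptions. We show that for any number of agents and *any* entitlements, some allocation gives every agent her $1/100$-quantile share. We further show that in any set of agents in which each holds a small part of the set's total entitlement, the quantile can be raised to $1/e-\varepsilon$, while all other agents keep their guarantee. The constant $1/e$ is optimal. The first result follows from an inequality for two agents who share a random supply. The second comes from a market with randomly perturbed budgets.

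## 1 Introduction.

We study the division of indivisible goods among agents with different entitlements, such as partners with unequal stakes or food banks serving populations of different sizes. Preferences are assumed only to be monotone, so goods may be complements. We ask what can be promised to an agent who knows only her own preference and her own entitlement.

### 1.1 Shares for general preferences and different entitlements.

Maximin-type shares cannot be promised at this generality. Arrange four goods in a $2\times2$ grid, and suppose that one agent needs a full row and another needs a full column. Each can split the goods into two satisfactory bundles, yet every allocation leaves one of them with value zero.

Babichenko, Feldman, Holzman and Narayan [5] proposed a benchmark that avoids this problem. An agent with entitlement $b$ considers a random bundle containing each good independently with probability $b$. A bundle gives her the *$q$-quantile share* if she weakly prefers it to the random bundle with probability at least $q$. Their central question is whether some constant $q>0$ can always be guaranteed, and they study it for equal entitlements.

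We address this question for arbitrary entitlements, where the quantile share is one of the few available notions [3]. With $n$ agents a union bound gives $q=1/n$. We know of no constant bound in the literature, even a conditional one. The usual reduction to equal entitlements does not work. If an agent is replaced by many clones of tiny entitlement, then each clone's random bundle is almost always empty, and the clones are promised nothing.

### 1.2 Prices and perturbed budgets.

Our proof of Theorem 1.2 has parallels with the work of Babaioff, Nisan and Talgam-Cohen [4], which builds on Budish [10]. They treat entitlements as budgets and perturb these at random to escape the obstructions caused by indivisibility. They derive share guarantees by showing that, at any prices, an agent can afford some bundle that meets her benchmark.

We use a similar affordability argument for quantile shares. In place of their pigeonhole step, we show that a random bundle is affordable with probability at least $1/e$. Our market also has a term that resembles a budget perturbation. The many goods of low individual importance can be traded as a single divisible commodity, and an agent's random share of them acts as Gaussian noise added to her budget. Unlike in [4], the noise is not vanishingly small, and we do not construct a competitive equilibrium.

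### 1.3 Our results.

#### 1.3.1 Main existence result: A constant quantile for all entitlements.

**Theorem 1.1 (Feasibility).** *For any number of agents with monotone valuations and arbitrary entitlements, there is an allocation that gives every agent her $1/100$-quantile share.*

The proof is elementary and self-contained. It gives more (Theorem 4.1). Suppose each member of a group is satisfied by her own random bundle with probability at least $1-q$, where $q\le 1/100$. Then one random bundle, drawn according to the group's total entitlement, can be divided so as to satisfy all members with probability at least $1-10q$. This bound does not depend on the size of the group.

#### 1.3.2 Main sharp result: The optimal quantile for small agents.

Write $b(I)$ for the total entitlement of a set $I$ of agents.

**Theorem 1.2 (Optimal quantile).** *For every $\varepsilon\in(0,1/e)$ there is $\delta>0$ with the following property. Consider agents with monotone valuations and arbitrary entitlements, and a set $I$ of agents such that $b_i\le\delta\, b(I)$ for all $i\in I$. Then there is an allocation that gives every agent in $I$ her $(1/e-\varepsilon)$-quantile share, and every other agent her $1/100$-quantile share.*

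In particular, if no entitlement exceeds $\delta$, then all agents get their $(1/e-\varepsilon)$-quantile share, however large the ratios between entitlements. Neither the number of goods nor these ratios affects $\delta$.

The constant $1/e$ cannot be improved [5]. Take $n$ equal agents and $n-1$ goods, with every agent wanting any one good. Some agent gets nothing, while the random bundle is empty with probability $(1-1/n)^{n-1}\to1/e$.

We do not determine the best constant that holds for all entitlement vectors. It lies between $1/100$ and $1/e$.

**Open Problem 1.** *Is the $1/e$-quantile share feasible for all entitlements?*

### 1.4 Organization.

Section 2 sets up the model. Section 3 proves an inequality for two agents, and Section 4 derives Theorem 1.1 from it. Section 5 develops the market with perturbed budgets, which Section 6 uses to prove Theorem 1.2. Section 7 discusses the limits of these results.

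### 1.5 Additional related work.

**Quantile shares.** For equal entitlements, [5] prove feasibility of $q=1/(2e)$ assuming the rainbow Erdős Matching Conjecture. They also give unconditional constants for additive, unit-demand and matroid-rank valuations. Jain, Mizgerd and Ravichandran [17] raise the conditional constant to $1/e$. Unconditionally, they prove feasibility for a *thinned* benchmark, in which each good is drawn with probability $c/n$; they take $c=1/250$, or $c=1/10$ for large $n$. Our benchmark is not thinned.

**Other shares.** The $\ell$-out-of-$d$ maximin share [4] and the AnyPrice share [2] allow different entitlements, but both fail in the grid example. We borrow from [2] the duality between affordability at all prices and lotteries over bundles. Feige's residual maximin share [14] is feasible for monotone valuations with equal entitlements. For additive valuations, Ezra and Garbuz [12] obtain asymptotically optimal ordinal maximin guarantees.

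**Techniques.** The connection between fractional matchings and small-deviation inequalities is due to Alon et al. [1]; see [11] for recent progress on the Erdős Matching Conjecture along these lines. We use the recent proof of Feige's $1/e$ conjecture [13, 15, 18], which builds on [22]. Lemma 3.1 is a discrete relative of the restricted hypercontractivity of Nourdin, Peccati and Yang [19], and is proved by the classical tensorization argument [8]. The shifting in Lemma 5.1 is standard; see [16] for the rainbow form.

## 2 Model.

We write $[j]=\{1,\dots,j\}$ and $(h,j]=[j]\setminus[h]$. A *power of two* may have a negative exponent.

### 2.1 Setting and quantile shares.

There is a set $M=[m]$ of goods and a set of $n$ agents. Agent $i$ has an entitlement $b_i>0$, with $\sum_i b_i=1$. She also has a valuation $v_i:2^M\to\mathbb R_{\ge0}$ that is monotone: $v_i(A)\le v_i(A')$ whenever $A\subseteq A'$. An allocation is a partition of $M$ among the agents.

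Let $X_b$ denote the random bundle that contains each good independently with probability $b$.

**Definition 2.1 (Quantile share [5]).** For $q\in(0,1)$, the $q$-quantile share of agent $i$ is the least value $\tau_i$ of $v_i$ such that $\Pr[v_i(X_{b_i})\le\tau_i]\ge q$.

### 2.2 Acceptable bundles and risk.

Let $\mathcal F_i=\{A:v_i(A)\ge\tau_i\}$ be the family of *acceptable* bundles of agent $i$. It is *increasing*, that is, closed under taking supersets. The *risk* of a family $\mathcal F$ at entitlement $b$ is
$$r_b(\mathcal F)=\Pr[X_b\notin\mathcal F].$$
By the minimality of $\tau_i$, we have $r_{b_i}(\mathcal F_i)<q$. It suffices to find pairwise disjoint acceptable bundles, since leftover goods can be given to anyone.

**Definition 2.2 (Pooling).** The *pool* of two increasing families is
$$\mathcal F\circ\mathcal G=\{A\cup A':A\in\mathcal F,\ A'\in\mathcal G,\ A\cap A'=\emptyset\}.$$

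This is the disjoint occurrence of van den Berg and Kesten [7]. The pool is increasing, and the operation is associative and commutative. To *merge* two agents is to replace them by one agent, whose entitlement is the sum of theirs and whose family is their pool.

The *scale* of an entitlement $b$ is the power of two $\beta$ with $\beta/2<b\le\beta$.

## 3 Pooling Two Agents.

In this section we bound the risk of a merged agent. The two agents split a random supply at random, in proportion to their entitlements. We first show that conditioning on the supply reveals little about whether either of them fails.

### 3.1 An inequality for decreasing functions.

**Lemma 3.1.** *Let $c,\alpha\in(0,1]$. Let $P$ be distributed as $X_c$, and let $X$ keep each good of $P$ independently with probability $\alpha$. For every nonincreasing $\varphi:2^M\to\mathbb R_{\ge0}$,*
$$\big\|\,\mathbb E[\varphi(X)\mid P]\,\big\|_2\le\|\varphi(X)\|_{1+\alpha}.$$

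**Proof.** Put $a=\alpha c$ and $u=1+\alpha\in(1,2]$.

First let $m=1$. Unless $\varphi$ is zero, we may normalize it so that $\varphi(\emptyset)=1$ and $\varphi(\{1\})=1-t$ with $t\in[0,1]$. The square of the left side is
$$1-c+c(1-\alpha t)^2=1-2at+a\alpha t^2.$$
Since $u\le2$, Taylor's theorem gives $(1-t)^u\ge1-ut+u\alpha t^2/2$. By Bernoulli's inequality, the square of the right side is therefore
$$\big(1+a((1-t)^u-1)\big)^{2/u}\ge1+\tfrac{2a}{u}\big((1-t)^u-1\big)\ge1-2at+a\alpha t^2.$$

For $m>1$, let $P',X'$ be the restrictions of $P,X$ to $[m-1]$, and let $x$ indicate whether $m\in X$. Put $\psi(P',x)=\mathbb E[\varphi(X',x)\mid P']$, which is nonincreasing in $x$. Then
$$\big\|\mathbb E[\varphi(X)\mid P]\big\|_2\le\big\|\,\|\psi\|_{L^u(x)}\big\|_{L^2(P')}\le\big\|\,\|\psi\|_{L^2(P')}\big\|_{L^u(x)}\le\|\varphi(X)\|_u.$$
The first step is the case $m=1$, the second is Minkowski's inequality (as $u\le2$), and the third is induction. ∎

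### 3.2 The risk of a pool.

**Proposition 3.2.** *Let $\mathcal F,\mathcal G$ be increasing, let $a,b>0$ with $a+b\le1$, and put $\alpha=a/(a+b)$. Then*
$$\sqrt{r_{a+b}(\mathcal F\circ\mathcal G)}\le r_a(\mathcal F)^{1/(1+\alpha)}+r_b(\mathcal G)^{1/(2-\alpha)}.$$

**Proof.** Draw $P$ as $X_{a+b}$. Put each good of $P$ independently in $X$ with probability $\alpha$, and otherwise in $Y$. Then $X$ and $Y$ are distributed as $X_a$ and $X_b$. Let
$$f(P)=\Pr[X\notin\mathcal F\mid P],\qquad g(P)=\Pr[Y\notin\mathcal G\mid P].$$
If $P\notin\mathcal F\circ\mathcal G$, then every split of $P$ fails one of the two agents, so $f(P)+g(P)\ge1$. Hence
$$\sqrt{r_{a+b}(\mathcal F\circ\mathcal G)}\le\|f+g\|_2\le\|f\|_2+\|g\|_2.$$
Apply Lemma 3.1 to the indicators of the complements of $\mathcal F$ and $\mathcal G$, with parameters $\alpha$ and $1-\alpha$ respectively. ∎

## 4 Feasibility for Arbitrary Entitlements.

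Merging two agents of comparable entitlements turns out to cost nothing. For a lopsided merge our bound is weaker, so we order the merges to keep these losses from accumulating.

**Theorem 4.1 (Pooling).** *Let $\mathcal F_1,\dots,\mathcal F_k$ be increasing families, and let $b_1,\dots,b_k>0$ have sum $b\le1$. If $r_{b_i}(\mathcal F_i)\le q$ for all $i$, where $0<q\le1/100$, then*
$$r_b(\mathcal F_1\circ\dots\circ\mathcal F_k)\le10q.$$

**Proof.** **Phase 1.** As long as two agents have the same scale, merge them. We claim that all risks stay at most $q$.

In such a merge, $\alpha\in[1/3,2/3]$. Put $\ell=\ln(1/q)>4$. The function $u\mapsto e^{-\ell/u}$ has second derivative $e^{-\ell/u}\ell(\ell-2u)/u^4$, so it is convex on $[1,2]$. Thus $q^{1/(1+\alpha)}+q^{1/(2-\alpha)}$ is convex in $\alpha$, and is at most its common value at the two endpoints:
$$q^{3/4}+q^{3/5}\le\big(100^{-1/4}+100^{-1/10}\big)\sqrt q<0.95\sqrt q.$$
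Proposition 3.2 proves the claim.

**Phase 2.** Now all scales are distinct. Start a group with the smallest agent, and merge the others into it in increasing order of entitlement. We claim that the group's risk stays at most $10q$.

When an agent of scale $\beta$ joins, her entitlement exceeds $\beta/2$, while that of the group is less than $\beta/2+\beta/4+\dots=\beta$. So her fraction $\alpha$ of the merged entitlement exceeds $1/3$. By Proposition 3.2, the square root of the new risk is at most $q^{1/(1+\alpha)}+(10q)^{1/(2-\alpha)}$.

- If $\alpha\ge2/3$, this is at most $q^{1/2}+(10q)^{3/4}\le(1+10^{1/4})\sqrt q<2.78\sqrt q$.
- If $1/3<\alpha<2/3$, it is at most $q^{3/5}+(10q)^{3/5}\le10^{-1/5}(1+10^{3/5})\sqrt q<3.15\sqrt q$.

Both bounds are below $\sqrt{10q}$. ∎

**Proof of Theorem 1.1.** Apply Theorem 4.1 to all agents, with $q=1/100$. The total entitlement is $1$, and $X_1=M$ with probability one. The risk of the pool is therefore either $0$ or $1$. Since it is at most $1/10$, we get $M\in\mathcal F_1\circ\dots\circ\mathcal F_n$. ∎

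## 5 Main Technical Tool.

We now build the market behind Theorem 1.2. After ordering the goods, we divide them into a *head* and a *tail*. Head goods are bought at prices, and tail goods are traded as money. The main step is Lemma 5.6, which shows that an agent can afford an acceptable purchase at all prices.

### 5.1 Ordering the goods.

A family is *shifted* if it is closed under replacing a good in a bundle by a smaller-numbered good outside that bundle. A *matching* of families $\mathcal F_i$ is a choice of pairwise disjoint bundles $A_i\in\mathcal F_i$.

**Lemma 5.1.** *Given families $\mathcal F_i$, there are shifted families $\mathcal F_i'$ with the same risks and the following property. If bundles $A_i\in\mathcal F'_i$ satisfy*
$$\sum_i|A_i\cap[j]|\le j\qquad\text{for all }j\in[m],\tag{1}$$
*then the families $\mathcal F_i$ have a matching.*

**Proof.** Fix $j<l$. In every family, replace each bundle $A$ with $l\in A$ and $j\notin A$ by $A-l+j$, unless the latter is already in that family. This preserves risks.

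Suppose the new families have a matching $(A_i)$ that is not a matching of the old ones. Then some $A_i$ is new, so it contains $j$ and not $l$, and $A_i-j+l$ is in agent $i$'s old family. No other bundle of the matching contains $j$, so no other is new. If some $A_k$ contains $l$, then it was not replaced, so $A_k-l+j$ is in agent $k$'s old family. Exchanging $j$ and $l$ thus gives a matching of the old families.

Every nontrivial step decreases the sum of all elements of all bundles. Repeating such steps therefore ends with shifted families $\mathcal F_i'$.

Now assume (1). List the pairs $(i,l)$ with $l\in A_i$ in nondecreasing order of $l$. By (1), the $t$-th pair has $l\ge t$. Give good $t$ to the agent of that pair. The resulting bundles are disjoint. Each arises from $A_i$ by moving goods to smaller or equal positions, one at a time starting from the smallest, so it lies in $\mathcal F'_i$. ∎

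From here on we work with the shifted families, and aim only at (1).

### 5.2 Three known inequalities.

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$, and let $\Phi$ be the standard normal distribution function.

**Theorem 5.2 (Feige's inequality [15, 18]).** *If $Y_1,\dots,Y_k$ are independent and nonnegative, with means at most $\mu>0$, then $\Pr[\sum Y_l<\mathbb E\sum Y_l+\mu]\ge1/e$.*

**Theorem 5.3 (Sakhanenko [20]; see [21]).** *There is an absolute constant $c_0$ such that the following holds. Independent centered variables $\zeta_1,\dots,\zeta_k$ with finite fourth moments can be coupled with independent centered Gaussians $\zeta'_1,\dots,\zeta'_k$ of the same variances so that*
$$\mathbb E\max_{j\le k}\Big|\sum_{l\le j}(\zeta_l-\zeta'_l)\Big|^4\le c_0\sum_l\mathbb E\zeta_l^4.$$

**Theorem 5.4 (Ehrhard–Borell inequality [9]; see [6]).** *Let $G_i\subseteq\mathbb R^d$ be finitely many closed sets of positive measure. Let $\alpha_i>0$ satisfy $\sum_i\alpha_i\ge1$ and $\alpha_k-\sum_{i\ne k}\alpha_i\le1$ for all $k$. Then*
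$$\Phi^{-1}\Big(\gamma\Big(\sum_i\alpha_iG_i\Big)\Big)\ge\sum_i\alpha_i\Phi^{-1}(\gamma(G_i)).$$

We use Theorem 5.4 in the following form.

**Clearing rule.** *Let $G_i$ be closed sets with $\gamma(G_i)\ge\Phi(-z_i)$, where $z_i\in\mathbb R$, and let $\sigma_i>0$. If $2\max_i\sigma_i\le\sum_i\sigma_i$ and $\sum_i\sigma_iz_i<0$, then there are $g_i\in G_i$ with $\sum_i\sigma_ig_i=0$.*

To see this, let $\sigma_1$ be the largest, and put $\alpha_i=\sigma_i/\sigma_1$ for $i\ge2$. These coefficients satisfy the conditions of Theorem 5.4. So $\sum_{i\ge2}\alpha_iG_i$ has measure at least $\Phi(-\sum_{i\ge2}\alpha_iz_i)>\Phi(z_1)$. The set $-G_1$ has measure at least $1-\Phi(z_1)$, and hence the two sets intersect.

We also use the fact that translating a set by a vector $y$ changes its Gaussian measure by at most $\|y\|_2$.

### 5.3 Definitions.

Fix $\varepsilon\in(0,1/e)$. We choose constants in the following order, each depending on the earlier ones: a large power $L\ge2^{45}$ of $32$, a large integer $n_0\ge4$, and a small $\delta>0$. Put
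$$\theta=L^{-3/5},\qquad R=L^2,\qquad s(t)=\min\{\theta t,\ t^{2/5}\}.$$
Thus $s(t)=\theta t$ for $t\le L$, and $s(t)=t^{2/5}$ for $t\ge L$. The notation $o(1)$ stands for a quantity bounded by a function of $L$ alone that tends to zero as $L\to\infty$.

Write $r_i=r_{b_i}(\mathcal F_i)$ and $\sigma_i=\sqrt{b_i(1-b_i)}$. Given a cutoff $h<m$, the *head* is $[h]$ and the *tail* is $(h,m]$. For $g\in\mathbb R^{(h,m]}$, let $W_g(j)=\sum_{h<l\le j}g_l$, which is zero for $j\le h$.

Given a head bundle $B\subseteq[h]$ and an *allowance* $a:(h,m]\to\mathbb R$, let $G_i(B,a)$ be the set of vectors $g$ for which some $T\subseteq(h,m]$ satisfies $B\cup T\in\mathcal F_i$ and
$$|T\cap[j]|\le b_i(j-h)+\sigma_iW_g(j)+a(j)\qquad\text{for all }j\in(h,m].\tag{2}$$
This set is a finite union of closed polyhedra. It consists of the perturbations of agent $i$'s proportional supply of tail goods under which she can complete $B$ to an acceptable bundle.

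**Lemma 5.5.** *Let $\beta>0$ satisfy $\beta h\ge L$, and let $a(j)=(\sigma_i^2/\beta)^{1/4}(\beta j)^{1/3}$. For $B=X_{b_i}\cap[h]$,*
$$\mathbb E\,\gamma(G_i(B,a))\ge1-r_i-o(1).$$

**Proof.** Let $T=X_{b_i}\cap(h,m]$. The centered indicator of each good has variance $\sigma_i^2$ and fourth moment at most $\sigma_i^2$. Apply Theorem 5.3 independently to the blocks $(2^kh,2^{k+1}h]\cap M$, for $k\ge0$. This couples $T$ with a standard Gaussian vector $g$, with the pair $(T,g)$ independent of $B$.

By Markov's inequality, the largest partial-sum error within block $k$ exceeds
$$\kappa_k=\tfrac15(\sigma_i^2/\beta)^{1/4}(2^k\beta h)^{1/3}$$
with probability at most $625c_0(2^k\beta h)^{-1/3}$. These probabilities sum to $O(L^{-1/3})$. Outside these events, the total error at a position $j$ in block $k$ is at most $\kappa_0+\dots+\kappa_k\le5\kappa_k\le a(j)$, so (2) holds. If also $B\cup T\in\mathcal F_i$, then $g\in G_i(B,a)$. ∎

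### 5.4 Affordability with a perturbed budget.

For the rest of this section, fix a scale $\beta\le\theta^2/8$. We consider agents of scale $\beta$ with $r_i\le1/e-\varepsilon$. For them, $\sqrt\beta/2\le\sigma_i\le\sqrt\beta$. Put
$$h=L/\beta,\qquad j_0=\theta/\beta,\qquad a_\beta(j)=(\beta j)^{1/3}-s(\beta j)+s(L),$$
and assume $h<m$. Both $h$ and $j_0$ are integers, and $j_0\ge8$.

A *purchase* of agent $i$ is a pair $(B,z)$ such that
$$B\subseteq(j_0,h],\qquad|B|\le R,\qquad|z|\le R,\qquad\gamma(G_i(B,a_\beta))\ge\Phi(-z).$$
Think of $z$ as the amount of money that she needs in addition to $B$. It may be negative.

**Lemma 5.6 (Affordability).** *For all prices $p_1\ge\dots\ge p_h\ge0$ and every $\lambda\ge0$, agent $i$ has a purchase $(B,z)$ with*
$$p(B)+\lambda(z+\varepsilon/4)\le(1-\theta)\,b_i\,p([h]),$$
*where $p(B)=\sum_{l\in B}p_l$.*

**Proof.** Let $B$ contain each good of $(j_0,h]$ independently with probability $(1-\theta)b_i$. Let $Z$ be an independent standard Gaussian. We show that with positive probability, $(B,Z)$ is both a purchase and affordable.

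*Being a purchase.* Let $a$ be as in Lemma 5.5, so that $a(j)\le(\beta j)^{1/3}$. Define $y\in\mathbb R^{(h,m]}$ by $\sigma_iy_l=s(\beta l)-s(\beta(l-1))$. Then $\sigma_iW_y(j)=s(\beta j)-s(L)$, and so $G_i(B,a)+y\subseteq G_i(B,a_\beta)$. By Cauchy–Schwarz,
$$\|y\|_2^2\le\frac{\beta}{\sigma_i^2}\int_L^\infty s'(t)^2\,dt=O(L^{-1/5}).$$

Next, the law of $B$ is within total variation distance $o(1)$ of the law of $X_{b_i}\cap[h]$. Indeed, deleting the goods of $[j_0]$ has an effect with probability at most $b_ij_0\le\theta$. Lowering the other probabilities has relative entropy at most $h\theta^2b_i/(1-b_i)\le2L^{-1/5}$, and Pinsker's inequality applies.

Lemma 5.5 now gives $\mathbb E\,\gamma(G_i(B,a_\beta))\ge1-r_i-o(1)$. Since $\Phi(-Z)$ is uniform on $(0,1)$, this expectation equals $\Pr[\gamma(G_i(B,a_\beta))\ge\Phi(-Z)]$. Also $\Pr[|B|>R]\le L/R$ and $\Pr[|Z|>R]\le1/R^2$. For large $L$, then, $(B,Z)$ is a purchase with probability at least $1-1/e+\varepsilon/2$.

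*Being affordable.* Put $\mu=b_ip_{j_0}$. We claim that
$$\Pr[p(B)+\lambda Z\le\mathbb E\,p(B)+\mu]\ge1/e.\tag{3}$$
If $\mu=0$, then $p(B)=0$ and the probability is at least $1/2$.

Otherwise, replace $Z$ by $Z_k=(2\sum_{l\le k}\xi_l-k)/\sqrt k$, where the $\xi_l$ are independent fair bits. Up to an additive constant, $p(B)+\lambda Z_k$ is a sum of independent nonnegative variables. Those coming from goods have mean at most $\mu$. The others have mean $\lambda/\sqrt k$, which is at most $\mu$ for large $k$. Theorem 5.2 gives (3) for $Z_k$. The event is a closed half-line, so (3) passes to the limit by the central limit theorem.

Since prices are nonincreasing and $(1-\theta)j_0\ge1$,
$$\mathbb E\,p(B)+\mu\le(1-\theta)b_i\,p([h]).$$
Replacing $Z$ by $Z+\varepsilon/4$ in (3) costs at most $\varepsilon/4$ in probability. So $(B,Z)$ is affordable with probability at least $1/e-\varepsilon/4$.

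The two probabilities sum to more than $1$. ∎

### 5.5 The demand of many agents of one scale.

**Proposition 5.7.** *Let $C$ be a set of at least $n_0$ agents as in Section 5.4. There are purchases $(B_i,z_i)$, for $i\in C$, with $\sum_{i\in C}\sigma_iz_i<0$ and the following property. For any $g_i\in G_i(B_i,a_\beta)$, there are bundles $A_i\in\mathcal F_i$, disjoint from $[j_0]$, such that for all $j\in[m]$,*
$$\sum_{i\in C}|A_i\cap[j]|\le b(C)\,j-\tfrac14|C|\,s(\beta j)+\sum_{i\in C}\sigma_iW_{g_i}(j).\tag{4}$$

**Proof.** *From prices to lotteries.* Map each purchase of agent $i$ to the vector with coordinates $|B\cap[j]|-(1-\theta)b_ij$ for $j\in[h]$, and $z+\varepsilon/4$. The image is nonempty and compact.

Suppose its convex hull misses the nonpositive orthant. Then some nonnegative vector $(\pi_1,\dots,\pi_h,\lambda)$ has a positive inner product with every point of the image. This contradicts Lemma 5.6 for the prices $p_l=\sum_{j\ge l}\pi_j$. Hence agent $i$ has a lottery over purchases with
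$$\mathbb E|B_i\cap[j]|\le(1-\theta)b_ij\quad(j\le h),\qquad\mathbb E z_i\le-\varepsilon/4.$$

*Rounding the head.* Draw the purchases independently. The integer $\theta j_0/8$ divides $h$. Call its multiples in $(j_0,h]$ *grid points*; there are at most $8L/\theta^2$ of them.

At a grid point $j$ we have $\theta b(C)j/8\ge\theta^2|C|/16$. By Chebyshev's inequality, the bound
$$\sum_{i\in C}|B_i\cap[j]|\le(1-7\theta/8)\,b(C)j$$
fails with probability at most $256R^2/(\theta^4|C|)$. Similarly, $\sum\sigma_iz_i$ has mean at most $-\varepsilon|C|\sqrt\beta/8$ and variance at most $|C|\beta R^2$. So it is nonnegative with probability at most $64R^2/(\varepsilon^2|C|)$. For large $n_0$, some outcome avoids all these failures. Fix such an outcome.

Every $j\in(j_0,h]$ has a grid point between $j$ and $(1+\theta/8)j$, and no $B_i$ meets $[j_0]$. Hence for all $j\le h$,
$$\sum_{i\in C}|B_i\cap[j]|\le(1-3\theta/4)\,b(C)j\le b(C)j-\tfrac38|C|\,s(\beta j).$$

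*Adding the tail.* Let $A_i=B_i\cup T_i$, where $T_i$ witnesses $g_i\in G_i(B_i,a_\beta)$. For $j\le h$, the last display gives (4). For $j>h$, add (2) over $i\in C$ to that display at $h$. The saving per agent is
$$\tfrac38s(L)-a_\beta(j)\ge\tfrac38s(\beta j)-(\beta j)^{1/3}\ge\tfrac14s(\beta j),$$
where the last step uses $\beta j\ge L\ge8^{15}$. ∎

## 6 The Optimal Quantile for Small Agents.

Proposition 5.7 handles every scale that has many agents. The remaining agents are too few at their scales for averaging to apply. We let them trade in the tail market of one well-chosen scale, and pay for their excess demand out of the savings in (4).

**Proof of Theorem 1.2.** If $I$ is empty, apply Theorem 1.1. Otherwise define the acceptable families using the quantile $1/e-\varepsilon$ in $I$, and $1/100$ outside $I$.

**Step 1: Preparation.** If there are agents outside $I$, merge them into a single agent $0$. Her entitlement is $b_0=1-b(I)$, and $\sigma_0^2\le b(I)$. By Theorem 4.1, her risk is at most $1/10$. If there are no such agents, omit all terms for agent $0$ below.

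Add worthless goods until $m>L/\beta$ for every scale $\beta$ occurring in $I$. This changes no risks. Then apply Lemma 5.1.

Let $\rho$ be the least power of two with $\rho\ge\delta b(I)$, and put $D=b(I)/\rho$. Every scale in $I$ is at most $\rho$. Since $\rho<2\delta$ and $D>1/(2\delta)$, choosing $\delta$ small ensures that $\rho\le\theta^2/8$ and that $D$ is as large as we wish in terms of $L$ and $n_0$.

Partition $I$ into *classes* by scale. A class is *large* if it has at least $n_0$ members. Call the members of the other classes *guests*. Summing geometric series gives
$$\sum_{\text{guests}}b_i\le2n_0\rho,\qquad\sum_{\text{guests}}(\sigma_i^2/\rho)^{1/4}\le7n_0.\tag{5}$$

**Step 2: Choosing a host.** Let $\beta'$ be the largest scale such that the classes of scale at least $\beta'$ have total entitlement at least $b(I)/2$. Since $\frac18\sum_{k\ge0}2^{-k/2}<\frac12$, one of these classes, $C^*$, of scale $\beta^*$, satisfies $b(C^*)\ge\frac18b(I)\sqrt{\beta^*/\rho}$. We call it the *host*, and put $h^*=L/\beta^*$. It is large, because
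$$|C^*|\ge\frac{b(I)}{8\sqrt{\beta^*\rho}}\ge\frac D8\ge n_0.\tag{6}$$

Define the total saving
$$\Lambda(j)=\tfrac14\sum_{C\text{ large}}|C|\,s(\beta_Cj),$$
where $\beta_C$ is the scale of $C$. This function is nondecreasing.

By the choice of $\beta'$, the classes of scale at most $\beta^*$ hold at least $b(I)/2$. By (5), the large ones among them hold at least $b(I)/3$. For these classes, $s(\beta_Cj)=\theta\beta_Cj$ whenever $j\le h^*$. Therefore
$$\Lambda(j)\ge\tfrac1{12}\theta\,b(I)\min\{j,h^*\}\qquad\text{for all }j.\tag{7}$$
For $j>h^*$, the host alone gives, by (6) and $\beta^*\le\rho$,
$$\Lambda(j)\ge\tfrac14|C^*|(\beta^*j)^{1/3}\ge\tfrac1{32}D(\rho j)^{1/3}.\tag{8}$$

**Step 3: Heads for the guests and agent $0$.** For each of these agents, use the cutoff $h^*$ and the allowance $a_i(j)=(\sigma_i^2/\rho)^{1/4}(\rho j)^{1/3}$. Lemma 5.5 applies with $\beta=\rho$, since $\rho h^*\ge L$. Put $j_1=\theta/\rho$.

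Let $B=X_{b_i}\cap[h^*]$. The averages $|B\cap[j]|/j$ form a martingale as $j$ decreases. For a guest, Doob's inequality shows that with probability at least $9/10-\theta$,
$$B\cap[j_1]=\emptyset\quad\text{and}\quad|B\cap[j]|\le10b_ij\ \text{ for all }j\le h^*.\tag{9}$$
For agent $0$, Doob's inequality applied to the squared deviations shows that
$$|B\cap[j]|\le b_0j+\tfrac1{48}\theta\,b(I)j\quad\text{for all }j_1\le j\le h^*,\tag{10}$$
except with probability at most
$$\frac{48^2\sigma_0^2}{j_1\theta^2b(I)^2}\le\frac{48^2}{\theta^3D}\le\frac1{10}.$$

In both cases, the expectation of $\gamma(G_i(B,a_i))$ times the indicator of the stated event is at least $1-1/e-1/10-o(1)$, which exceeds $1/2$. So we can fix a head bundle $B_i$ satisfying (9) or (10), respectively, with $\gamma(G_i(B_i,a_i))\ge1/2$. Set $z_i=0$.

**Step 4: Clearing the tail markets.** Apply Proposition 5.7 to every large class. For a large class $C$ other than the host, $n_0\ge4$ implies $2\max_C\sigma_i\le\sum_C\sigma_i$. The clearing rule gives vectors $g_i\in G_i(B_i,a_{\beta_C})$ with $\sum_C\sigma_ig_i=0$.

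The host class, the guests and agent $0$ form one market, with cutoff $h^*$. In it $\sum\sigma_iz_i<0$, and every $\sigma_i$ is at most $\sqrt{b(I)}$. By (6),
$$\sum_{i\in C^*}\sigma_i\ge\frac{b(I)}{16\sqrt\rho}=\frac{\sqrt{D\,b(I)}}{16}\ge2\sqrt{b(I)}.$$
So the clearing rule applies to this market as well.

Let $A_i\in\mathcal F_i$ be the bundles corresponding to the chosen vectors $g_i$.

**Step 5: Checking supply.** We verify (1). No agent of $I$ has a good in $[j_1]$, so (1) holds for $j\le j_1$.

For $j>j_1$, sum (4) over the large classes, and add the bounds (2), (9) and (10) for the other agents. The Gaussian terms cancel within each market. By (5) and $\sigma_0^2/\rho\le D$,
$$\sum_i|A_i\cap[j]|\le j-\Lambda(j)+\Big(20n_0\rho+\tfrac1{48}\theta\,b(I)\Big)\min\{j,h^*\}+\mathbf 1_{j>h^*}\big(7n_0+D^{1/4}\big)(\rho j)^{1/3}.$$
For large $D$, we have $20n_0\rho\le\theta b(I)/48$ and $7n_0+D^{1/4}\le D/64$. By (7) and (8), each of the last two terms is then at most $\Lambda(j)/2$. Thus (1) holds.

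Lemma 5.1 now gives disjoint acceptable bundles. Remove the worthless goods, and divide the bundle of agent $0$ among the agents she represents. ∎

## 7 Conclusions and Discussion.

### 7.1 Summary of contributions.

A constant quantile share can be guaranteed for all monotone preferences and all entitlements. Agents who are small relative to a group containing them can all be given a quantile close to the optimal $1/e$. Theorems 1.1 and 4.1 use no outside results beyond textbook inequalities. Theorem 1.2 relies on the three theorems of Section 5.2.

### 7.2 Where to go from here.

**Entitlements that depend on the good.** It is essential that an agent's entitlement be the same for all goods. Consider $k$ goods and $k+1$ agents. Agent $j\le k$ needs good $j$, and is entitled to it with probability $1-\eta$. The last agent needs any one good, and is entitled to each with probability $\eta$. The risks are $\eta$ and $(1-\eta)^k$, which can both be made arbitrarily small, yet some agent must go unsatisfied. It would be interesting to know which fractional allocations can be rounded with a constant quantile.

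**Lossless pooling.** Theorem 4.1 loses a factor of $10$ in the risk, and the loss arises only from the second phase of merges. We ask whether, for a small enough constant $q$, pooling two agents of risk at most $q$ always gives risk at most $q$.

**Computation.** Our results concern existence. We have not addressed the number of preference queries needed to find the allocations.
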